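\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\gnd}{\mathbb{G}_{n,d}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tp}{^{\mathsf{T}}}

\title{Linear-Degree Sum-of-Squares Lower Bounds\\ for Sparse Random Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that sum-of-squares needs degree $\Omega(n)$ to refute $c$-colorability of a random $d$-regular graph whenever $c\ge 1+\sqrt d$. This is within a factor of two of the number of colors refuted in degree $2$. For independent set and max-cut, we prove that degree $\Omega(n)$ does not improve on the eigenvalue bound, including its leading constant as $d\to\infty$. All three results follow from one criterion: a Markov random field that forgets its state along every long path yields a pseudo-distribution of linear degree on every sparse graph.
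\end{abstract}

\section{Introduction}

For a large constant $d$, a random $d$-regular graph on $n$ vertices has chromatic number about $d/(2\ln d)$ and independence number about $(2\ln d/d)\,n$ \cite{FL92}. Its largest cut contains a fraction about $\frac12+0.763/\sqrt d$ of the edges \cite{DMS17}. The bounds that we know how to \emph{certify} efficiently are weaker. The least adjacency eigenvalue is $-2\sqrt{d-1}$ up to $o(1)$ \cite{Fri08}, and Hoffman's inequalities and their analogue for cuts then give
\begin{equation}\label{eq:spectral}
\chi(G)\ge\frac{\sqrt d}{2},\qquad
\alpha(G)\le\frac{2n}{\sqrt d},\qquad
\frac{\operatorname{maxcut}(G)}{|E|}\le\frac12+\frac1{\sqrt d}.
\end{equation}
Whether anything short of exponential time can do substantially better is a basic question about random constraint satisfaction problems (CSPs). Bandeira et al.~\cite{BBKMW21} gave evidence that the eigenvalue bounds for coloring and cuts are hard to beat. The natural test is the \emph{sum-of-squares (SoS)} hierarchy, which proves \eqref{eq:spectral} in degree $2$.

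\subsection{CSP Hierarchies on Random Graphs}

For hierarchies without a convex component, random graphs are known to be very hard. Conneryd, de Rezende, Nordstr\"om, Pang, and Risse~\cite{CdRNPR} proved that polynomial calculus needs linear degree to refute even $3$-colorability. Conneryd, Ghannane, and Pang~\cite{CGP26} turned this into a level lower bound of $n\cdot d^{-O(d)}$ for cohomological $k$-consistency.

As the latter paper points out, these results cannot extend to SoS or to its combination SDA with affine integer programming \cite{CZ25,CNP24}, since both refute $\sqrt d/2$ colors at the lowest level \cite{BKM19}. This leaves the range between $\sqrt d/2$ and $d/(2\ln d)$ colors. The recent proofs that approximate graph coloring is NP-hard \cite{FMW26,OAI26} do not address this range, as they concern graphs produced by reductions.

\subsection{Lower Bounds for Sum-of-Squares}

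Linear-degree SoS lower bounds are known for random CSPs whose constraints support a pairwise independent distribution \cite{Gri01,Sch08,BCK15,KMOW17}; see \cite{CDX26} for recent work on constraints without literals. An edge constraint has no such distribution, because the colors at its two ends must be correlated.

Work on random graphs has therefore used spectral methods and pseudo-calibration. For coloring, degree $2$ is understood on random regular graphs \cite{BKM19}, and there are higher-degree bounds on dense random graphs \cite{KM21,PX25}. For independent set, Jones et al.~\cite{JPRTX21} treated average degree $d\ge\log^2n$. Kothari, Potechin, and Xu~\cite{KPX24} treated constant average degree, and showed that degree $2D$ cannot certify $\alpha(G)=o(n/(D^4\sqrt d))$. Both bounds become trivial once the SoS degree exceeds a fixed power of $d$. For max-cut on random regular graphs, Mohanty, Raghavendra, and Xu~\cite{MRX20} showed that degree $4$ does not beat the eigenvalue bound asymptotically. Degree $n^{\delta}$ is known for the dense Sherrington--Kirkpatrick model \cite{GJJPR20}.

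To our knowledge, for none of the three problems was a nontrivial SoS lower bound known on bounded-degree random graphs at a degree growing with $n$.

\subsection{Our Contributions}

We prove such bounds at linear degree, which is optimal up to a constant factor.

\begin{theorem}[Informal]\label{th:col-informal}
Fix $d\ge3$ and $c\ge1+\sqrt d$. With high probability, SoS needs degree $\Omega(n)$ to refute $c$-colorability of a random $d$-regular graph. For $c\ge200\sqrt d$ it needs degree $n/d^{O(1)}$, even when $d$ is a small power of $n$.
\end{theorem}

The full statement is Theorem~\ref{th:col}. It also gives linear level lower bounds for SDA when $d\ge10$ and $c\ge2+\sqrt d$. Together with \eqref{eq:spectral}, this places the threshold for both hierarchies at $\Theta(\sqrt d)$ colors, for all levels up to a small multiple of $n$. The condition $d\le(c-1)^2$ is essentially the Kesten--Stigum threshold of the planted coloring model.

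For the other two problems we obtain the correct leading constant.

\begin{theorem}[Informal]\label{th:opt-informal}
For every $\eps>0$ there is a $C$ such that the following holds with high probability for $C\le d\le n^{1/C}$. On a random $d$-regular graph, SoS of degree $n/d^{C}$ can certify neither
\[
\alpha(G)<\frac{(2-\eps)n}{\sqrt d}
\qquad\text{nor}\qquad
\frac{\operatorname{maxcut}(G)}{|E|}<\frac12+\frac{1-\eps}{\sqrt d}.
\]
\end{theorem}

The full statement is Theorem~\ref{th:opt}. The proofs use only that small subgraphs are sparse and that short cycles are rare. They involve no norm bounds for random matrices.

\subsection{Technical Overview}

\paragraph{Star Systems:}
We give each vertex a random variable that describes its whole star, and glue adjacent stars along the data on their common edge. On a tree this defines a Markov random field. We call the system \emph{forgetful} if the two ends of every path of some fixed length are exactly independent. Adjacent vertices may still be strongly correlated. Theorem~\ref{th:main} turns any forgetful system on a sparse graph into a pseudo-distribution. Pairwise independent CSPs correspond to systems that forget within three steps of the factor graph. The notion is related to the finitely dependent colorings of Holroyd and Liggett~\cite{HL16}.

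\paragraph{Positivity:}
We define local distributions on closed sets, as in \cite{AR03,BCK15,KMOW17}. The last two of these works prove positivity by a Gram--Schmidt process. We instead deform the system continuously into a product measure and show that the moment matrix is never singular along the way. The key fact is that conditioning on a closed set does not increase the degree of a polynomial. Similar continuity arguments are used for the Bethe Hessian \cite{WF09,FM17}.

\paragraph{Applications:}
For coloring, we orient the graph along an auxiliary proper coloring, as in \cite{CdRNPR,CGP26}. The out-neighbors of a vertex can avoid its color and still be pairwise independent if there are at most $(c-1)^2$ of them. Every long path contains a vertex with both path edges directed away from it, and the path forgets there.

For independent set and max-cut, we add hidden variables that act as a shift register. If $N$ is a nilpotent shift, then the eigenvalues of $N+N\tp$ approach $\pm2$, which is the source of the constant in \eqref{eq:spectral}. The max-cut construction is modeled on incremental message passing \cite{Mon21}, with Brownian motion replaced by a martingale of prescribed absolute value \cite{PS79}.

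\subsection{Paper Organization}

Section~\ref{sec:prelim} contains preliminaries, and Section~\ref{sec:main} proves the general criterion. Section~\ref{sec:col} applies it to coloring. Section~\ref{sec:chains} builds star systems from Markov chains, and Section~\ref{sec:opt} uses these for independent set and max-cut. Section~\ref{sec:concl} lists open problems.

\section{Preliminaries}\label{sec:prelim}

\subsection{Graphs and Random Graphs}

Graphs are simple, and paths have distinct vertices. For $S\subseteq V$, we write $e(S)$ for the number of edges of the induced subgraph $G[S]$, and $N[S]$ for $S$ together with its neighbors. The uniform distribution on $d$-regular graphs with $n$ vertices is $\gnd$, where $dn$ is even. ``With high probability'' refers to $n\to\infty$.

\begin{definition}[Sparse, clean]
A graph is \emph{$(L,\eta)$-sparse} if $e(S)\le(1+\eta)|S|$ whenever $|S|\le L$. A vertex is \emph{$R$-clean} if it lies in no connected subgraph that has at most $3R$ vertices and contains a cycle.
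\end{definition}

The next lemma is standard. We include a proof because $d$ may grow.

\begin{lemma}\label{lem:random}
Fix $R\ge2$, let $\eta=1/(12R)$, and let $3\le d\le n^{1/(100R)}$. With high probability, $G\sim\gnd$ is $(nd^{-72R},\eta)$-sparse and all but at most $\sqrt n$ of its vertices are $R$-clean.
\end{lemma}

\begin{proof}
Let $F$ be a set of at most $dn/8$ pairs and let $uv\notin F$. A $d$-regular graph containing $F\cup\{uv\}$ has at least $dn-2|F|-2d(d+1)\ge dn/2$ ordered edges $(x,y)$ outside $F$ with $x\notin N[u]$ and $y\notin N[v]$. Replacing $uv,xy$ by $ux,vy$ gives a $d$-regular graph containing $F$, and each such graph arises in at most $d^2$ ways. Hence any $m\le dn/8$ given pairs are all edges with probability at most $(2d/n)^m$.

Put $L=nd^{-6/\eta}=nd^{-72R}$. For $s\le L$, the probability that some set of $s$ vertices spans more than $(1+\eta)s$ edges is at most
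\[
\Bigl(\frac{en}{s}\Bigr)^{s}\Bigl(\frac{eds}{n}\Bigr)^{(1+\eta)s}
\le\bigl(d^5(s/n)^\eta\bigr)^s\le3^{-s}(s/L)^{\eta s}.
\]
The sum over $s$ tends to $0$ since $L\to\infty$. Finally, the expected number of cycles of length at most $3R$ is at most $3R(2d)^{3R}$, and each makes at most $3Rd^{3R}$ vertices unclean. The product is $o(\sqrt n)$, so Markov's inequality applies.
\end{proof}

\subsection{Functions on Product Spaces}

Let $(\Omega_v,\nu_v)$, $v\in V$, be finite probability spaces with full support. Write $\Omega_X=\prod_{v\in X}\Omega_v$ and $\nu_X=\prod_{v\in X}\nu_v$. Let $\cV_s$ be the span of the real functions on $\Omega_V$ that depend on at most $s$ coordinates.

Every function has a unique \emph{Efron--Stein decomposition} $f=\sum_Tf_T$, where $f_T$ depends only on the coordinates in $T$ and has mean zero in each of them. If $f$ depends only on $X$, then $f_T=0$ unless $T\subseteq X$. In particular, $f\in\cV_s$ if and only if $f_T=0$ for all $|T|>s$.

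\subsection{CSP Hierarchies}

A family of probability distributions $p_X$ on $\Omega_X$, for $|X|\le k$, is \emph{consistent} if $p_Y$ is the marginal of $p_X$ whenever $Y\subseteq X$. Such a family defines a linear functional $\pE f=\sum_T\E_{p_T}f_T$ on $\cV_k$. It satisfies $\pE f=\E_{p_X}f$ whenever $f$ depends only on $X$.

\begin{definition}[Pseudo-distribution]
A consistent family is a \emph{level-$k$ pseudo-distribution} if $\pE f^2\ge0$ for all $f\in\cV_{\lfloor k/2\rfloor}$.
\end{definition}

Applying a map to each $\Omega_v$ turns a pseudo-distribution into another one of the same level.

Level-$k$ SoS \emph{accepts} $G$ as $c$-colorable if there is a level-$k$ pseudo-distribution with $\Omega_v=[c]$ in which each $p_X$ is supported on proper colorings of $G[X]$. The functional $\pE$ then rules out SoS refutations of degree $k$ of the usual encoding by Boolean variables. In the same way, a level-$k$ pseudo-distribution on independent sets or on cuts prevents degree-$k$ SoS from certifying any upper bound below its $\pE$-value.

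Level-$k$ SDA accepts if, for some such pseudo-distribution, there are in addition integer-valued functions on the sets $[c]^X$, $|X|\le k$, that sum to $1$, have consistent marginals, and vanish outside the supports of the $p_X$. Conventions for the level differ by constant factors, which does not affect our results.

\section{From Forgetful Star Systems to Sum-of-Squares}\label{sec:main}

This section proves the criterion behind all of our lower bounds.

\begin{definition}[Star system]
A \emph{star system} on $G$ consists of a distribution $\rho_e$ on a finite set for each edge $e$, a finite probability space $(\Omega_v,\nu_v)$ for each vertex $v$, and a random variable $y_{v,e}$ on $\Omega_v$ with distribution $\rho_e$ for each edge $e$ at $v$. Outcomes of probability zero are discarded. A configuration $\omega\in\Omega_S$ is \emph{matching} if $y_{u,e}(\omega_u)=y_{v,e}(\omega_v)$ for every edge $e=uv$ of $G[S]$.
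\end{definition}

For distinct edges $e,f$ at $v$, let $P_{e,f}$ be the matrix of conditional probabilities of $y_{v,f}$ given $y_{v,e}$. Along any path, these matrices define a Markov chain of \emph{edge variables}.

\begin{definition}[Forgetful]
A star system is \emph{$R$-forgetful} if the following conditions hold.
\begin{description}
\item[Paths:] On every path with $R$ edges, the first and last edge variables are independent.
\item[Cycles:] For every cycle with edges $e_1,\dots,e_\ell$, the matrix $P_{e_1,e_2}P_{e_2,e_3}\cdots P_{e_\ell,e_1}$ has trace $1$.
\end{description}
\end{definition}

\begin{theorem}\label{th:main}
Let $R,d\ge2$ and $\eta=1/(12R)$. Let $G$ be an $(L,\eta)$-sparse graph of maximum degree at most $d$ with an $R$-forgetful star system. For $1\le k\le\eta^2L/(8d)$, there is a level-$k$ pseudo-distribution on the spaces $\Omega_v$ with the following properties.
\begin{enumerate}
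\item Every $X$ with $|X|\le k$ lies in a set $\cl(X)$ of size at most $2|X|/\eta$ such that the support of $p_X$ consists of the restrictions to $X$ of the matching configurations on $\cl(X)$.
\item If $v$ is $R$-clean, then $p_{\{v\}}=\nu_v$.
\end{enumerate}
\end{theorem}

We fix the data of the theorem until its proof is complete. For an edge $e=uv$ and $\lambda\in[0,1]$, define
\[
\kappa_e(\omega_u,\omega_v)=\frac{\one[y_{u,e}(\omega_u)=y_{v,e}(\omega_v)]}{\rho_e(y_{u,e}(\omega_u))},
\qquad
\kappa_e^\lambda=\lambda\kappa_e+1-\lambda.
\]
For $S\subseteq V$, let $\mu_S^\lambda$ be the nonnegative measure on $\Omega_S$ with density $\prod_{e\subseteq S}\kappa_e^\lambda$ with respect to $\nu_S$.

\begin{lemma}\label{lem:identities}
For every $\lambda\in[0,1]$, each of the following $\nu$-averages is identically $1$:
\begin{enumerate}
\item the average of $\kappa_e^\lambda$ over either endpoint of $e$;
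\item the average of $\prod\kappa_e^\lambda$ along a path with $R$ edges, over its internal vertices;
\item the average of $\prod\kappa_e^\lambda$ along a cycle, over all its vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda=1$. The first item is immediate. In the second, let $y$ and $y'$ be the values that the two ends give to the first and last edge variables. The average is $(P_{e_1,e_2}\cdots P_{e_{R-1},e_R})(y,y')/\rho_{e_R}(y')=1$. In the third, the average is the trace in the cycle condition.

For general $\lambda$, the product is a convex combination of products of $\kappa_e$ over subsets of the edges. The full set has just been treated. Any other subset averages to $1$ by repeated use of the first item.
\end{proof}

We omit the superscript $\lambda$ in the next two subsections. Their results hold for every $\lambda\in[0,1]$.

\subsection{Closure and Peeling}

Put $\delta(S)=(1+2\eta)|S|-e(S)$. By sparsity, $\delta(S)\ge\eta|S|$ whenever $|S|\le L$.

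\begin{definition}[Closed set]
A set $K$ is \emph{closed} if $|K|\le L/2$ and $\delta(S)>\delta(K)$ for all $S\supsetneq K$ with $|S|\le L$.
\end{definition}

The empty set is closed. For $|X|\le\eta L/4$, let $\cl(X)$ be a largest minimizer of $\delta$ among the supersets of $X$ of size at most $L$. Then $\eta|\cl(X)|\le\delta(X)\le2|X|$. Hence $|\cl(X)|\le2|X|/\eta\le L/2$, and $\cl(X)$ is closed. It does not depend on $\lambda$.

\begin{lemma}[Peeling lemma]\label{lem:peel}
Let $K$ be closed, and let $K\cup T\subseteq S$ with $|S|\le L$. There is a set $S'$ with $K\cup T\subseteq S'\subseteq S$ such that $\mu_S$ and $\mu_{S'}$ have the same marginal on $K\cup T$, and every vertex of $S'\setminus(K\cup T)$ has degree at least $2$ in $G[S']$. Moreover, every component $B$ of $G[S'\setminus K]$ satisfies the following, where $j=|B\cap T|$.
\begin{enumerate}
\item We have $j\ge1$, and at most $j$ edges join $B$ to $K$.
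\item If $G[B]$ contains a cycle, then $|B|\le3R(2j-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start from $S$ and, for as long as possible, delete one of the following from outside $K\cup T$. Degrees refer to the current induced subgraph.
\begin{itemize}
\item A vertex of degree at most $1$.
\item The internal vertices of a path with $R$ edges, if they all have degree $2$.
\item A component that is a cycle.
\end{itemize}
By Lemma~\ref{lem:identities}, each deletion replaces the current measure by its marginal. Let $S'$ be the final set. From now on, degrees refer to $G[S']$.

Fix a component $B$. Let $b$ be the number of edges between $B$ and $K$, and put $x=e(B)+b-|B|$. Since $B$ is connected, $b\le x+1$. If $x=-1$, then $b=0$ and $G[B]$ is a tree. It has a vertex of degree at most $1$, which must lie in $T$, so both items hold.

Suppose $x\ge0$. Let $Z$ consist of the vertices of $B$ that lie in $T$ or have degree at least $3$. All other vertices of $B$ have degree $2$, so
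\[
\sum_{v\in Z}(\deg v-2)=\sum_{v\in B}(\deg v-2)=2x-b.
\]
Vertices of $T$ contribute at least $-2$ to this sum, and the other vertices of $Z$ contribute at least $1$. Thus $|Z|\le3j+2x$.

Since no further deletion is possible, the components of $G[B\setminus Z]$ are paths with at most $R-1$ vertices. Each sends two edges to $Z\cup K$. There are at most $\sum_{v\in Z}\deg v+b=2|Z|+2x$ such edges, and hence at most $|Z|+x$ paths. It follows that
\[
|B|\le|Z|+(R-1)(|Z|+x)\le3R(j+x).
\]
As $K$ is closed, $\delta(K\cup B)>\delta(K)$. This says that $x<2\eta|B|\le(j+x)/2$, so $x\le j-1$. We conclude that $j\ge1$, $b\le j$, and $|B|\le3R(2j-1)$.
\end{proof}

Take $T=\varnothing$ in Lemma~\ref{lem:peel}. Then $S'=K$, so the marginal of $\mu_S$ on a closed subset $K$ is $\mu_K$. In particular, taking $K=\varnothing$ shows that $\mu_S$ is a probability measure whenever $|S|\le L$.

For $|X|\le\eta L/4$, define $p_X$ as the marginal on $X$ of $\mu_K$, where $K$ is any closed superset of $X$. Two choices $K$ and $K'$ give the same result, since $\mu_K$ and $\mu_{K'}$ are both marginals of $\mu_{K\cup K'}$. The family $(p_X)$ is therefore consistent, and it defines a functional $\pE$ on $\cV_{\lfloor\eta L/4\rfloor}$.

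\subsection{Positivity}

The next lemma says that conditioning on a closed set does not increase degree.

\begin{lemma}\label{lem:condition}
Let $K$ be closed, and let $f$ depend only on $T$, where $|K\cup T|\le\eta L/4$. There is a function $f^K$ on $\Omega_K$ such that
\[
\pE[fg]=\E_{\mu_K}[f^Kg]\qquad\text{for every function $g$ on $\Omega_K$.}
\]
It depends only on $(T\cap K)\cup\partial$, where $\partial$ is a set of at most $|T\setminus K|$ vertices of $K$, each with a neighbor outside $K$. If $T\subseteq K$, then $f^K=f$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:peel} with $S=\cl(K\cup T)$, so that $\pE[fg]=\E_{\mu_{S'}}[fg]$. Let $f^K$ be the $\nu$-average, over the coordinates in $S'\setminus K$, of the product of $f$ and all $\kappa_e$ with $e\subseteq S'$ and $e\not\subseteq K$. This function satisfies the displayed identity.

Let $\partial$ be the set of vertices of $K$ with a neighbor in $S'\setminus K$. Summing the first item of Lemma~\ref{lem:peel} over the components gives $|\partial|\le|T\setminus K|$. If $T\subseteq K$, there are no components.
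\end{proof}

\begin{lemma}[Nondegeneracy]\label{lem:nondeg}
Let $\lambda<1$ and $s\le\eta^2L/(16d)$. For every nonzero $f\in\cV_s$ there is a $g\in\cV_s$ with $\pE[fg]>0$.
\end{lemma}

\begin{proof}
Let $W$ be a largest set with $f_W\ne0$, and let $K=\cl(N[W])$. Then $|K|+s\le2(d+1)s/\eta+s\le\eta L/4$, so Lemma~\ref{lem:condition} applies to every nonzero $f_T$. Put $g=\sum_T(f_T)^K$. This is a function on $\Omega_K$ that belongs to $\cV_s$, and
\[
\pE[fg]=\E_{\mu_K}[g^2].
\]
Since $\lambda<1$, the measure $\mu_K$ has full support. It therefore suffices to show that $g\ne0$.

We compute the Efron--Stein component $g_W$. The sets $T\subseteq K$ together contribute exactly $f_W$. If $T\not\subseteq K$, then $|T\cap K|<|T|\le|W|$. Also $\partial\cap W=\varnothing$, because all neighbors of $W$ lie in $K$. Thus $(f_T)^K$ depends on a set that does not contain $W$, and it contributes nothing. Hence $g_W=f_W\ne0$.
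\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $s=\lfloor k/2\rfloor$, and consider the symmetric bilinear form $(f,g)\mapsto\pE^\lambda[fg]$ on the finite-dimensional space $\cV_s$. It depends continuously on $\lambda$, as closures do not depend on $\lambda$. At $\lambda=0$ it is the inner product of $L^2(\nu_V)$, so it is positive definite. By Lemma~\ref{lem:nondeg}, no eigenvalue passes through zero for $\lambda\in[0,1)$. The form is therefore positive semidefinite at $\lambda=1$, and we take the family $(p_X)$ at this value.

The first property holds because $\mu^1_S$ is supported exactly on the matching configurations. For the second, apply Lemma~\ref{lem:peel} with $K=\varnothing$, $T=\{v\}$, and $S=\cl(T)$. The graph $G[S']$ is connected and contains $v$. If it contained a cycle, it would have at most $3R$ vertices, which is impossible as $v$ is clean. So it is a tree in which only $v$ can have degree below $2$. Thus $S'=\{v\}$ and $p_{\{v\}}=\nu_v$.
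\end{proof}

Since $8d/\eta^2=1152R^2d\le d^{8R}$ for $d\ge3$, Lemma~\ref{lem:random} gives the following.

\begin{corollary}\label{cor:main}
Fix $R\ge2$ and let $3\le d\le n^{1/(100R)}$. With high probability, the conclusion of Theorem~\ref{th:main} holds for every $R$-forgetful star system on $G\sim\gnd$ and all $k\le nd^{-80R}$, and at most $\sqrt n$ vertices are not $R$-clean.
\end{corollary}

\section{Lower Bounds for Graph Coloring}\label{sec:col}

The main result of this section is Theorem~\ref{th:col}.

\begin{theorem}\label{th:col}
There is an absolute constant $C$ such that each of the following holds with high probability for $G\sim\gnd$.
\begin{enumerate}
\item If $d\ge3$ is fixed and $d\le(c-1)^2$, then level-$k$ SoS accepts $G$ as $c$-colorable for all $k\le nd^{-Cd}$.
\item If $d\ge10$ is fixed and $d\le(c-1)(c-2)$, then level-$k$ SDA accepts $G$ as $c$-colorable for all $k\le nd^{-Cd}$.
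\item If $3\le d\le n^{1/C}$ and $c\ge200\sqrt d$, then level-$k$ SoS accepts $G$ as $c$-colorable for all $k\le nd^{-C}$.
\end{enumerate}
\end{theorem}

Fix a proper coloring of $G$ with labels $1,\dots,d+1$, and direct every edge toward its smaller label. We call the out-neighbors of a vertex its \emph{children}. A \emph{source} of a path or cycle is a vertex with two of its edges directed away from it. Every cycle has a source. A path without a source consists of at most two directed paths that end at a common vertex.

Both star systems in this section have the following form. Each vertex $v$ has a uniformly distributed \emph{state} $s_v$, which determines its color. The variable on an edge $u\to v$ is $s_v$. The space $(\Omega_u,\nu_u)$ is a joint distribution of $s_u$ and the states of the children of $u$, such that
\begin{itemize}
\item[(A)] no child has the color of $u$, and
\item[(B)] the states of the children are uniform and pairwise independent.
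\end{itemize}
By (A), matching configurations give proper colorings. By (B), the transition matrix at a source has identical rows. The cycle condition therefore holds, and the first and last edge variables of any path with a source are independent.

\begin{lemma}\label{lem:ks}
If $3\le d\le(c-1)^2$, then there is a $(2d+1)$-forgetful system of this form whose states are the colors in $[c]$. If $d\le(c-1)(c-2)$, it can be chosen so that every outcome allowed by \textup{(A)} has positive probability.
\end{lemma}

\begin{proof}
Choose $s_u$ uniformly. Form a list containing each of the other $c-1$ colors exactly $c-1$ times, shuffle it uniformly, and give its first entries to the children. Two children have the same color with probability
\[
\frac{c-2}{(c-1)^2-1}=\frac1c.
\]
The distribution is invariant under permutations of $[c]$, so (B) follows. Directed paths have at most $d$ edges, and hence every path with $2d+1$ edges has a source.

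For the last claim, use $c-2$ copies of each color. The collision probability is then $(c-3)/(c^2-3c+1)<1/c$. For independent uniform colors different from $s_u$, it is $1/(c-1)>1/c$. A mixture of the two distributions with positive weights has collision probability exactly $1/c$.
\end{proof}

To obtain a polynomial dependence on $d$, we make directed paths forget as well. We split each state into a list of colors and a choice from that list. Children react only to the list of their parent, while a parent biases only the choice of each child.

\begin{lemma}\label{lem:lists}
If $q$ is a prime with $q^2\ge512d$, then there is a $5$-forgetful system of this form with $4q$ colors.
\end{lemma}

\begin{proof}
Regard $[4]=\{1,2,3,4\}$ as a subset of $\F_q$. Since $q^2\ge d+1$, we can give each vertex $v$ a polynomial $h_v$ over $\F_q$, of degree at most $2$ and with zero constant term, so that adjacent vertices get different polynomials. The state of $v$ is a pair $s_v=(a_v,b_v)\in\F_q\times[4]$, and its color is $(b_v,\,a_v+h_v(b_v))$.

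\emph{One child.} Fix $u$, a child $v$, and the value $a_v$. For $a\in\F_q$, let
\[
Z_v(a)=\{b\in[4]:a_v+h_v(b)=a+h_u(b)\},\qquad D_v=\{a:Z_v(a)\ne\varnothing\}.
\]
The nonempty sets $Z_v(a)$ partition $[4]$ into parts of size at most $2$, since $h_v-h_u$ is not constant. Choose a permutation $\sigma$ of $[4]$ that maps each part to a set disjoint from it. For example, list the parts consecutively and shift cyclically by two. Put
\[
\varphi_v(a,s_v)=\one[\sigma(b_v)\in Z_v(a)]-\one[b_v\in Z_v(a)].
\]
Then $1+\varphi_v\ge0$, with equality when $b_v\in Z_v(a)$. The function $\varphi_v$ has mean zero over $b_v$ and also over $a$. It vanishes for $a\notin D_v$, and for fixed $s_v$ it is nonzero for exactly two values of $a$.

For distinct children $v$ and $w$, put $\Delta_{vw}(s_v,s_w)=\E_a[\varphi_v\varphi_w]$. This function has absolute value at most $2/q$, has mean zero over each of $b_v$ and $b_w$, and vanishes if $D_v\cap D_w=\varnothing$.

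\emph{The star.} Choose $s_u$ and all the $a_v$ uniformly and independently, and write $a=a_u$. Call a pair of children $\{v,w\}$ \emph{eligible} if $D_v\cap D_w\ne\varnothing$ and $a\notin D_v\cup D_w$. Mark each eligible pair independently with probability $8/q$. A marked pair is \emph{linked} if no other marked pair intersects it.

Let $\theta_{vw}$ be the probability that $\{v,w\}$ is linked, given only $a$, $a_v$, and $a_w$. For any third child $w'$, the set $D_{w'}$ is a uniformly random translate of a set of size at most $4$. It meets a given such set with probability at most $16/q$. For an eligible pair we thus have
\[
\theta_{vw}\ge\frac8q\Bigl(1-2d\cdot\frac{16}{q}\cdot\frac8q\Bigr)\ge\frac4q.
\]
Put $r_{vw}=1-|D_v\cup D_w|/q\ge1/2$. Now make the following choices independently, where densities are relative to the uniform distribution. For each child $v$ in no linked pair, choose $b_v$ with density $1+\varphi_v$. For each linked pair, choose $(b_v,b_w)$ with density $1-\Delta_{vw}/(\theta_{vw}r_{vw})$, which is nonnegative by the bounds above.

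\emph{Verification.} In a linked pair we have $\varphi_v=\varphi_w=0$, and both marginals are uniform. So in all cases $b_v$ has density $1+\varphi_v$. In particular $b_v\notin Z_v(a)$, which gives (A), and averaging over $a$ shows that $s_v$ is uniform. Given $a$, $a_v$, and $a_w$, the pair $(b_v,b_w)$ has density
\[
(1+\varphi_v)(1+\varphi_w)-\one[a\notin D_v\cup D_w]\,\Delta_{vw}/r_{vw}.
\]
The average over $a$ is $1+\Delta_{vw}-\Delta_{vw}=1$, which gives (B).

Finally, a path with $5$ edges and no source contains a directed path $v_0\to v_1\to v_2\to v_3$. Its edge variables are $s_{v_1},s_{v_2},s_{v_3}$. The value $a_{v_2}$ is independent of $s_{v_1}$, and the distribution of $s_{v_3}$ given $s_{v_2}$ depends only on $a_{v_2}$. Hence $s_{v_1}$ and $s_{v_3}$ are independent, and the system is $5$-forgetful.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:col}]
The first item follows from Lemma~\ref{lem:ks} and Corollary~\ref{cor:main} with $R=2d+1$, by mapping each configuration at $v$ to the color of $v$. The third follows in the same way from Lemma~\ref{lem:lists} with $R=5$, since there is a prime between $23\sqrt d$ and $50\sqrt d$.

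For the second item we use \cite[Theorem~6.1]{CGP26}. For fixed $d\ge10$, it states that with high probability, cohomological $k'$-consistency accepts $G$ as $3$-colorable for $k'=\lfloor nd^{-C'd}\rfloor$, where $C'$ is an absolute constant. By the definition of that algorithm, there are then integer weights on the $3$-colorings of sets of at most $k'$ vertices that sum to $1$ on each set and have consistent marginals. Moreover, every coloring of nonzero weight extends to a proper coloring of any superset of size at most $k'$.

Take the pseudo-distribution given by the second system in Lemma~\ref{lem:ks}, and choose $C$ so large that $24Rk\le k'$. If $|X|\le k$, then a coloring of $X$ with nonzero weight extends to a proper coloring of $G[\cl(X)]$. Since every outcome allowed by (A) has positive probability, this coloring comes from a matching configuration on $\cl(X)$. By Theorem~\ref{th:main}, its restriction to $X$ lies in the support of $p_X$. Hence SDA accepts.
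\end{proof}

\section{Star Systems from Markov Chains}\label{sec:chains}

Forgetfulness involves only two edges of each star at a time. We show here that for large $d$ it suffices to specify this pairwise information, subject to an eigenvalue condition.

Given a distribution $\pi$ on a finite set, we identify a symmetric kernel $\Gamma(a,b)$ with the operator $f\mapsto\E_{b\sim\pi}\Gamma(\cdot,b)f(b)$. We call $\Gamma$ \emph{centered} if it maps constants to zero.

\begin{lemma}\label{lem:exchange}
For all $\ell$ and $\eps>0$ there is a $d_0$ such that the following holds. Let $\pi$ be a distribution on a set $\Sigma$ of size at most $\ell$, with $d\pi(a)\ge d_0$ for all $a$. Let $\Gamma$ be a centered symmetric kernel such that $I+(d-1)\Gamma$ has all eigenvalues in $[\eps,2]$. Then there is a distribution on $\Sigma^d$ in which every two coordinates have joint distribution $\pi(a)\pi(b)(1+\Gamma(a,b))$.
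\end{lemma}

\begin{proof}
Let $a_0$ be a most likely element. The functions $f_a=(\one_a-\pi(a))/\sqrt{\pi(a)}$, $a\ne a_0$, form a basis of the mean-zero functions. Their Gram matrix has eigenvalues in $[\pi(a_0),1]$. Hence the matrix
\[
H_{ab}=\langle f_a,(I+(d-1)\Gamma)f_b\rangle
\]
has eigenvalues in $[\eps/\ell,2]$. For large $d_0$, the matrix $H'=H-\operatorname{diag}(1/(4d\pi(a)))$ is positive semidefinite. Apply $(H')^{1/2}$ to a vector of independent uniform signs. The result $w$ has mean zero, covariance $H'$, and norm at most $\sqrt{2\ell}$.

Any real number $m+t$, with $m$ an integer and $|t|\le\frac12$, is the mean of an integer random variable of variance exactly $\frac14$. To obtain it, give $m\pm1$ probability $(t\pm\frac12)^2/2$ and give $m$ the rest. Round the numbers $d\pi(a)+\sqrt{d\pi(a)}\,w_a$ independently in this way to integers $n_a$, and put $n_{a_0}=d-\sum_{a\ne a_0}n_a$. For large $d_0$, all the $n_a$ are nonnegative. They have means $d\pi(a)$, and for mean-zero $f$ and $g$,
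\[
\E\Bigl[\sum_an_af(a)\sum_bn_bg(b)\Bigr]=d\,\langle f,(I+(d-1)\Gamma)g\rangle,
\]
since this holds by construction for the basis $(f_a)$.

Let $(Y_1,\dots,Y_d)$ be a uniformly shuffled list with $n_a$ copies of each $a$. Then $Y_1\sim\pi$. The left-hand side above equals $d\langle f,g\rangle+d(d-1)\,\E f(Y_1)g(Y_2)$. Hence $\E f(Y_1)g(Y_2)=\langle f,\Gamma g\rangle$, as required.
\end{proof}

A \emph{triple law} on $\Sigma$ is a distribution $\rho_3$ on $\Sigma^3$ that is invariant under reversal and has the same marginal $\rho_2$ on its first two and last two coordinates. Let $\rho_1$ be its one-coordinate marginal. A triple law defines a stationary second-order Markov chain $z_0,z_1,\dots$ in which every three consecutive terms have distribution $\rho_3$. We call it \emph{$R$-forgetful} if $(z_0,z_1)$ is independent of $(z_{R-1},z_R)$.

For each $z$, put $\pi_z(a)=\rho_2(z,a)/\rho_1(z)$, and define a centered symmetric kernel $\Gamma_z$ on the support of $\pi_z$ by
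\[
\rho_3(a,z,b)=\rho_1(z)\,\pi_z(a)\,\pi_z(b)\,(1+\Gamma_z(a,b)).
\]

\begin{lemma}\label{lem:chain}
Let $\rho_3$ be an $R$-forgetful triple law. Suppose that for each $z$, either $\Gamma_z=0$ or the pair $(\pi_z,\Gamma_z)$ satisfies the hypotheses of Lemma~\ref{lem:exchange}. If a $d$-regular graph satisfies the hypotheses of Theorem~\ref{th:main}, apart from having a star system, and $k\ge2$, then it has a level-$k$ pseudo-distribution with $\Omega_v=\Sigma$ such that for every edge $uv$:
\begin{enumerate}
\item the support of $p_{\{u,v\}}$ is contained in that of $\rho_2$;
\item if $u$ or $v$ is $R$-clean, then $p_{\{u,v\}}=\rho_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define $\nu_v$ as follows. Choose $z\sim\rho_1$ for $v$. Then choose values for its $d$ neighbors, independently from $\pi_z$ if $\Gamma_z=0$ and by Lemma~\ref{lem:exchange} otherwise. The variable on an edge records the values of its two endpoints, and has distribution $\rho_2$.

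Along a path or cycle, every transition matrix is the transition matrix $P$ of the chain $(z_i,z_{i+1})$. By assumption, $P^{R-1}$ has identical rows, which is the path condition. It also follows that the eigenvalues of $P$ are $1,0,\dots,0$. So every positive power of $P$ has trace $1$, which is the cycle condition.

Apply Theorem~\ref{th:main} and keep only the value that each vertex assigns to itself. In a matching configuration, the resulting pair on an edge $e=uv$ equals both $y_{u,e}$ and $y_{v,e}$. The two items follow.
\end{proof}

\section{Lower Bounds for Independent Set and Max-Cut}\label{sec:opt}

The main result of this section is Theorem~\ref{th:opt}.

\begin{theorem}\label{th:opt}
For every $\eps>0$ there is a $C$ such that the following holds with high probability for $C\le d\le n^{1/C}$ and $G\sim\gnd$. For all $2\le k\le nd^{-C}$, there are level-$k$ pseudo-distributions
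\begin{enumerate}
\item on independent sets, with $\pE$-expected size at least $(2-\eps)n/\sqrt d$, and
\item on cuts, with $\pE$-expected fraction of cut edges at least $\frac12+(1-\eps)/\sqrt d$.
\end{enumerate}
\end{theorem}

Throughout this section we fix $0<\eps<1/2$, and put $\tau=\lceil1/\eps\rceil$ and $R=2\tau+3$. We assume that $d$ is large in terms of $\eps$. Implicit constants may depend on $\eps$.

\begin{lemma}[Independent set]\label{lem:is}
There is an $R$-forgetful triple law on $2\tau+1$ states that satisfies the hypotheses of Lemma~\ref{lem:chain} and has a state $*$ with $\rho_2(*,*)=0$ and $\rho_1(*)\ge(2-5\eps)/\sqrt d$.
\end{lemma}

\begin{proof}
Let $\beta=(1-\eps)/\sqrt d$, and let $N$ be the $\tau\times\tau$ shift matrix, so that $N^\tau=0$. Put
\[
M=\beta(N+N\tp),\qquad Q=-\beta^2NN\tp.
\]
Let $e_1,\dots,e_\tau$ be an orthonormal eigenbasis of $M$, where $e_1$ has the least eigenvalue $-\gamma$. Testing on the alternating vector gives $2\beta(1-1/\tau)\le\gamma\le2\beta$.

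\emph{The law.} The states are $0$ and $j^+,j^-$ for $j\in[\tau]$, and $*=1^+$. Put $r=\eps/(2\tau)$, and define $p>0$ by $p+p^2/r=\gamma$. Then $p=\gamma-O(1/d)\ge(2-5\eps)/\sqrt d$. Give $*$ probability $p$, give each other nonzero state probability $r$, and give $0$ the remaining probability $\rho_1(0)\ge1-\eps$. Define vectors
\[
\psi(0)=0,\qquad
\psi(*)=\frac{e_1}{\sqrt\gamma},\qquad
\psi(1^-)=-\frac pr\cdot\frac{e_1}{\sqrt\gamma},\qquad
\psi(j^\pm)=\pm\frac{e_j}{\sqrt{2r}}\quad(j\ge2).
\]
Under $\rho_1$ we have $\E\psi=0$ and $\E\psi\psi\tp=I$. Put $J(a,b)=1+\psi(a)\tp M\psi(b)$. Then $J(*,*)=0$ and $J(0,\cdot)=1$, and all other values are $1+O(\beta)$. Define
\[
\rho_3(a,z,b)=\rho_1(a)\rho_1(z)\rho_1(b)\Bigl(J(a,z)J(z,b)+\frac{\one[z=0]}{\rho_1(0)}\,\psi(a)\tp Q\psi(b)\Bigr).
\]
The last term in parentheses is $O(\beta)$, so $\rho_3\ge0$. Thus $\rho_3$ is a triple law with $\rho_2(a,b)=\rho_1(a)\rho_1(b)J(a,b)$.

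For $z\ne0$ we have $\Gamma_z=0$. For $z=0$ we have $\pi_0=\rho_1$, and the nonzero eigenvalues of $\Gamma_0$ are those of $Q/\rho_1(0)$. Hence $I+(d-1)\Gamma_0$ has its eigenvalues in $[\eps,1]$. Also $d\pi_0(a)\ge dp=\Omega(\sqrt d)$ for all $a$, so Lemma~\ref{lem:exchange} applies.

\emph{Forgetfulness.} Given $z_0,\dots,z_i$ with $i\ge1$, the state $z_{i+1}$ has density $1+\langle\psi(\cdot),m_i\rangle$ with respect to $\rho_1$, where
\[
m_i=M\psi(z_i)+\frac{\one[z_i=0]}{\rho_1(0)}\,Q\psi(z_{i-1}).
\]
So $\psi(z_{i+1})$ has conditional mean $m_i$, and $z_{i+1}=0$ has conditional probability $\rho_1(0)$. The vectors $u_i=\E[\psi(z_i)\mid z_0,z_1]$ therefore satisfy $u_{i+2}=Mu_{i+1}+Qu_i$ for $i\ge1$. Equivalently,
\[
u_{i+2}-\beta N\tp u_{i+1}=\beta N\bigl(u_{i+1}-\beta N\tp u_i\bigr).
\]
Since $N^\tau=0$, we get $u_{i+1}=\beta N\tp u_i$ for $i\ge\tau+1$, and then $u_i=0$ for $i\ge2\tau+1$.

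Because $\psi(0)=0$, the pair $(z_{i+1},z_{i+2})$ has conditional density
\[
\bigl(1+\langle\psi(a),m_i\rangle\bigr)J(a,b)+\frac{\one[a=0]}{\rho_1(0)}\,\psi(b)\tp Q\psi(z_i)
\]
at $(a,b)$, given $z_0,\dots,z_i$. This is affine in $m_i$ and $\psi(z_i)$, whose means given $(z_0,z_1)$ are $u_{i+1}$ and $u_i$. For $i=2\tau+1$ both means vanish. So $(z_{R-1},z_R)$ has distribution $\rho_2$ for every value of $(z_0,z_1)$.
\end{proof}

\begin{lemma}[Max-cut]\label{lem:cut}
There is an $R$-forgetful triple law on $\Sigma=\{\pm1\}^\tau$ that satisfies the hypotheses of Lemma~\ref{lem:chain} and has
\[
\Pr_{(a,b)\sim\rho_2}[a_\tau\ne b_\tau]\ge\frac12+\frac{1-3\eps}{\sqrt d}.
\]
\end{lemma}

\begin{proof}
Let $\beta=-(1-\eps)/\sqrt d$. Let $\pi$ be the distribution of the Markov chain $a=(a_1,\dots,a_\tau)$ on $\{\pm1\}$ with $a_1$ uniform and $\E[a_{t+1}\mid a_t]=\sqrt{t/(t+1)}\,a_t$. Put
\[
\xi_t(a)=\sqrt t\,a_t-\sqrt{t-1}\,a_{t-1}.
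\]
Given $a_1,\dots,a_{t-1}$, the variable $\xi_t$ has mean $0$ and second moment $1$. In particular, the $\xi_t$ are orthonormal. Their sum is $\sqrt\tau\,a_\tau$.

\emph{The law.} Define $m_0=0$ and $m_t(a,b)=\xi_t(a)-\beta m_{t-1}(b,a)$. This quantity depends only on the first $t$ entries of $a$ and $b$. Put
\begin{align*}
F(z\mid a)&=\pi(z)\prod_{t=1}^\tau\Bigl(1+\beta\xi_t(z)\,m_{t-1}(a,z)\Bigr),\\
F(z\mid a,b)&=\pi(z)\prod_{t=1}^\tau\Bigl(1+\beta\xi_t(z)\bigl(m_{t-1}(a,z)+m_{t-1}(b,z)\bigr)\\
&\hspace{3.2cm}+\beta^2\bigl(\xi_t(z)^2-1\bigr)\,m_{t-1}(a,z)\,m_{t-1}(b,z)\Bigr).
\end{align*}
For large $d$ every factor is positive. The $t$-th factor has mean $1$ when the $t$-th entry of $z$ is drawn according to $\pi$ given the earlier entries. Therefore, for $z_0,\dots,z_\ell\in\Sigma$, the product
\begin{equation}\label{eq:path}
F(z_0\mid z_1)\,\prod_{i=1}^{\ell-1}F(z_i\mid z_{i-1},z_{i+1})\;F(z_\ell\mid z_{\ell-1})
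\end{equation}
is the distribution of a process that runs for $\tau$ rounds on a path. In round $t$, each vertex independently draws its $t$-th entry, with probabilities determined by the earlier entries of itself and its neighbors.

We claim that summing \eqref{eq:path} over $z_0$ gives the same product for the shorter path. Sum over the entries of $z_0$ from last to first. The last entry occurs only in the last round of $F(z_0\mid z_1)$, which sums to $1$. For $t<\tau$, the $t$-th entry then occurs only in round $t$ of $z_0$ and in round $t+1$ of $z_1$. The latter factor is affine in $m_t(z_0,z_1)$. Under the former, $\xi_t(z_0)$ has mean $\beta m_{t-1}(z_1,z_0)$, so $m_t(z_0,z_1)$ has mean zero. Setting it to zero removes $z_0$ from round $t+1$ of $z_1$. This proves the claim, and for $\ell=1$ the same argument leaves $\pi(z_1)$.

The case $\ell=2$ of \eqref{eq:path} is thus a triple law, with
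\[
\rho_1=\pi,\qquad
\rho_2(a,b)=F(a\mid b)F(b\mid a),\qquad
\rho_3(a,z,b)=F(a\mid z)F(z\mid a,b)F(b\mid z).
\]
Multiplying its transition probabilities gives exactly \eqref{eq:path}. In the process on the path, each $z_i$ is determined by the independent random choices made within distance $\tau$ of position $i$. Hence the triple law is $R$-forgetful.

\emph{The eigenvalue condition.} We have $\pi_z(a)=\pi(a)(1+O(\beta))=\Omega(1)$, and
\[
\Gamma_z(a,b)=\frac{\pi(z)F(z\mid a,b)}{F(z\mid a)F(z\mid b)}-1
=-\beta^2\sum_{t=1}^{\tau-1}\xi_t(a)\xi_t(b)+O(|\beta|^3).
\]
The sum is the kernel of an orthogonal projection in $L^2(\pi)$. So the eigenvalues of $I+(d-1)\Gamma_z$ lie within $O(d^{-1/2})$ of the interval $[1-(1-\eps)^2,1]$, and hence in $[\eps,2]$.

\emph{The value.} Expanding $\rho_2$ to first order gives
\[
\frac{\rho_2(a,b)}{\pi(a)\pi(b)}=1+\beta\sum_{t=2}^\tau\bigl(\xi_t(a)\xi_{t-1}(b)+\xi_{t-1}(a)\xi_t(b)\bigr)+O(\beta^2).
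\]
Since $a_\tau=\tau^{-1/2}\sum_t\xi_t(a)$, it follows that $\E[a_\tau b_\tau]=2\beta(1-1/\tau)+O(\beta^2)$. The probability that $a_\tau\ne b_\tau$ is therefore at least $\frac12+(1-\eps)^2/\sqrt d-O(1/d)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:opt}]
Choose $C\ge100R$ large enough for Lemmas~\ref{lem:is} and~\ref{lem:cut} to hold when $d\ge C$. By Corollary~\ref{cor:main}, with high probability Lemma~\ref{lem:chain} applies to both triple laws at level $k$. At most a fraction $n^{-1/2}\le1/d$ of the vertices are unclean, and at most the same fraction of the edges have two unclean endpoints.

For the first item, select the vertices in state $*$. Since $\rho_2(*,*)=0$, every local distribution is supported on independent sets. Each clean vertex is selected with probability at least $(2-5\eps)/\sqrt d$.

For the second item, put each vertex on the side given by the last entry of its state. Each edge with a clean endpoint is cut with probability at least $\frac12+(1-3\eps)/\sqrt d$.

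In both cases the unclean vertices change the normalized value by $O(1/d)$. Rescaling $\eps$ completes the proof.
\end{proof}

\section{Concluding Remarks}\label{sec:concl}

We have shown that exact independence along long paths suffices for SoS lower bounds of linear degree. On random regular graphs of large degree, this matches the eigenvalue bounds for independent set and max-cut asymptotically.

For coloring, a factor of two remains between $\sqrt d/2$ and $\sqrt d$ colors. The evidence in \cite{BBKMW21} points to the smaller value. The proof of Lemma~\ref{lem:is} uses that most vertices are in the inert state $0$, and we do not know how to remove this feature when every vertex needs a color.

A more general question is whether exact independence can be replaced by correlation decay below the Kesten--Stigum threshold. A positive answer would give SoS lower bounds for a wide class of sparse planted models.

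Finally, our degree bounds have the form $n/d^C$ with a large exponent, so they say nothing about dense graphs. It would be interesting to find the true trade-off between $d$ and the degree of the proof.

{\small
\begin{thebibliography}{99}
\setlength{\itemsep}{0pt}

\bibitem{AR03} M.~Alekhnovich and A.~Razborov. Lower bounds for polynomial calculus: non-binomial case. \emph{Proc. Steklov Inst. Math.}, 2003.

\bibitem{BBKMW21} A.~Bandeira, J.~Banks, D.~Kunisky, C.~Moore, and A.~Wein. Spectral planting and the hardness of refuting cuts, colorability, and communities in random graphs. \emph{COLT}, 2021.

\bibitem{BKM19} J.~Banks, R.~Kleinberg, and C.~Moore. The Lov\'asz theta function for random regular graphs and community detection in the hard regime. \emph{SIAM J. Comput.}, 2019.

\bibitem{BCK15} B.~Barak, S.~O. Chan, and P.~Kothari. Sum of squares lower bounds from pairwise independence. \emph{STOC}, 2015.

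\bibitem{CDX26} S.~O. Chan, T.~d'Orsi, and J.~Xu. Strongly refuting random CSP without literals. arXiv:2604.27336, 2026.

\bibitem{CNP24} S.~O. Chan, H.~T. Ng, and S.~Peng. How random CSPs fool hierarchies. \emph{STOC}, 2024.

\bibitem{CZ25} L.~Ciardo and S.~\v{Z}ivn\'y. Semidefinite programming and linear equations vs.\ homomorphism problems. \emph{STOC}, 2024.

\bibitem{CGP26} J.~Conneryd, Y.~Ghannane, and S.~Pang. Lower bounds for CSP hierarchies through ideal reduction. \emph{SODA}, 2026. arXiv:2511.17272.

\bibitem{CdRNPR} J.~Conneryd, S.~F. de Rezende, J.~Nordstr\"om, S.~Pang, and K.~Risse. Graph colouring is hard on average for polynomial calculus and Nullstellensatz. \emph{FOCS}, 2023.

\bibitem{DMS17} A.~Dembo, A.~Montanari, and S.~Sen. Extremal cuts of sparse random graphs. \emph{Ann. Probab.}, 2017.

\bibitem{FM17} Z.~Fan and A.~Montanari. How well do local algorithms solve semidefinite programs? \emph{STOC}, 2017.

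\bibitem{FMW26} Y.~Fei, D.~Minzer, and S.~Wang. On the hardness of 4-to-1 games with perfect completeness. arXiv:2610.12378, 2026.

\bibitem{Fri08} J.~Friedman. A proof of Alon's second eigenvalue conjecture and related problems. \emph{Mem. Amer. Math. Soc.}, 2008.

\bibitem{FL92} A.~Frieze and T.~{\L}uczak. On the independence and chromatic numbers of random regular graphs. \emph{J. Combin. Theory Ser. B}, 1992.

\bibitem{GJJPR20} M.~Ghosh, F.~G. Jeronimo, C.~Jones, A.~Potechin, and G.~Rajendran. Sum-of-squares lower bounds for Sherrington--Kirkpatrick via planted affine planes. \emph{FOCS}, 2020.

\bibitem{Gri01} D.~Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. \emph{Theoret. Comput. Sci.}, 2001.

\bibitem{HL16} A.~Holroyd and T.~Liggett. Finitely dependent coloring. \emph{Forum Math. Pi}, 2016.

\bibitem{JPRTX21} C.~Jones, A.~Potechin, G.~Rajendran, M.~Tulsiani, and J.~Xu. Sum-of-squares lower bounds for sparse independent set. \emph{FOCS}, 2021.

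\bibitem{KM21} P.~Kothari and P.~Manohar. A stress-free sum-of-squares lower bound for coloring. \emph{CCC}, 2021.

\bibitem{KMOW17} P.~Kothari, R.~Mori, R.~O'Donnell, and D.~Witmer. Sum of squares lower bounds for refuting any CSP. \emph{STOC}, 2017.

\bibitem{KPX24} P.~Kothari, A.~Potechin, and J.~Xu. Sum-of-squares lower bounds for independent set on ultra-sparse random graphs. \emph{STOC}, 2024.

\bibitem{MRX20} S.~Mohanty, P.~Raghavendra, and J.~Xu. Lifting sum-of-squares lower bounds: degree-2 to degree-4. \emph{STOC}, 2020.

\bibitem{Mon21} A.~Montanari. Optimization of the Sherrington--Kirkpatrick Hamiltonian. \emph{FOCS}, 2019.

\bibitem{OAI26} OpenAI. Hardness of finding large independent sets in three-colorable graphs. Preprint, github.com/openai/math, 2026.

\bibitem{PX25} A.~Potechin and J.~Xu. Sum-of-squares lower bounds for coloring random graphs. \emph{STOC}, 2025.

\bibitem{PS79} P.~Protter and M.~Sharpe. Martingales with given absolute value. \emph{Ann. Probab.}, 1979.

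\bibitem{Sch08} G.~Schoenebeck. Linear level Lasserre lower bounds for certain $k$-CSPs. \emph{FOCS}, 2008.

\bibitem{WF09} Y.~Watanabe and K.~Fukumizu. Graph zeta function in the Bethe free energy and loopy belief propagation. \emph{NIPS}, 2009.

\end{thebibliography}
}

\end{document}
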